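\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem*{thm*}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\C{\mathbf C}\def\A{\mathbf A}
\def\FF{\mathbb F}\def\PP{\mathbb P}
\def\fl{\mathfrak l}\def\fq{\mathfrak q}\def\fd{\mathfrak d}
\def\fs{\mathfrak s}\def\fX{\mathfrak X}
\def\cH{\mathcal H}\def\cN{\mathcal N}\def\cG{\mathcal G}
\def\cU{\mathcal U}\def\cW{\mathcal W}\def\cA{\mathcal A}
\def\sF{\mathsf F}\def\sV{\mathsf V}
\def\sg{\sigma}\def\om{\omega}\def\vt{\vartheta}\def\ve{\varepsilon}
\def\Nm{\mathrm N}\def\La{L^{\mathrm{alg}}}\def\Ap{\A_{F,f}^{(p)}}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
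\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Sym}{Sym}
\newcommand{\mx}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\subjclass[2020]{11F67, 11G15, 11G18}
\title[Hecke $L$-values modulo arbitrary primes]{On the non-vanishing of Hecke $L$-values modulo arbitrary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the $p$-adic valuations of the critical values of any Hecke character of a CM field stabilize under anticyclotomic twists of $\fl$-power conductor, for every $p$ prime to $\fl$. Neither ordinarity nor self-duality is assumed. We compute the stable valuation up to a constant, which vanishes if $p$ is unramified and the weight is small.
\end{abstract}
\maketitle
\tableofcontents

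\section*{Introduction}
We study the power of a prime $p$ dividing the critical Hecke $L$-values of a CM field in an anticyclotomic family. Let $F$ be totally real of degree $d$, let $K/F$ be a CM extension with conjugation $c$ and quadratic character $\tau$, and let $\Sigma$ be a CM type with period $\Omega_\infty$. Let $\chi$ be a Hecke character of $K$ of infinity type $k\Sigma+\kappa(1-c)$, with $k\ge1$ and all $\kappa_\sg\ge0$, and put $\chi_+=\chi|_{\A_F^\times}$. We call $\chi$ \emph{self-dual} if $\chi_+=\tau|\cdot|$, and \emph{residually self-dual} if this holds modulo the maximal ideal above $p$ on the uniformizers at almost all places.

Let $\fl$ be a prime of $F$ above $\ell\ne p$. Let $\Gamma^-\simeq\Z_\ell^{[F_\fl:\Q_\ell]}$ be the maximal torsion-free quotient of the ring class group of conductor $\fl^\infty$. Write $\fX$ for the group of its finite order characters, and $\fX_n$ for those of conductor dividing $\fl^n$. For $\nu\in\fX$ we have the algebraic number
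\[\La(\chi\nu)=\frac{\pi^\kappa\,\Gamma_\Sigma(k\Sigma+\kappa)\,L^{(\fl)}(0,\chi\nu)}{\Omega_\infty^{k\Sigma+2\kappa}},\qquad \Gamma_\Sigma(k\Sigma+\kappa)=\prod_\sg\Gamma(k+\kappa_\sg).\]
The analogue of Washington's theorem \cite{Was} is the property
\begin{equation*}\tag{NV}v_p(\La(\chi\nu))=0\quad\text{for almost all }\nu\in\fX,\end{equation*}
meaning all but finitely many $\nu$ if $F_\fl=\Q_\ell$, and a Zariski dense set otherwise. The local obstruction to (NV) is
\[\mu(\chi)=\sum_v\mu_p(\chi_v),\qquad \mu_p(\chi_v)=\inf_{x\in K_v^\times}v_p(\chi_v(x)-1),\]
where $v\nmid p\fl$ runs over the non-split places at which $\chi$ is ramified. Extending work of Hida \cite{Hid04}, Hsieh obtained the following result \cite[Theorems A and B]{Hsi}.

\begin{thm*}
Assume that $p>2$ is unramified in $F$, that $\Sigma$ is $p$-ordinary, that $K/F$ and $\chi$ are unramified at $p\fl$, and that $\mu(\chi)=0$. Then $\La(\chi\nu)$ is a $p$-adic unit for a Zariski dense set of $\nu$ in each of the following cases:
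\begin{itemize}
\item $\chi$ is self-dual with root number $+1$, its conductor is square-free at the ramified primes, and $\fl$ splits in $K$;
\item $\chi$ is not residually self-dual.
\end{itemize}
\end{thm*}

The stronger conclusion originally asserted for $F_\fl=\Q_\ell$ was affected by a gap in the underlying density theorem for CM points \cite{Hid}. For ordinary $p\nmid2D_F$, He \cite{He} computed the valuation on a Zariski dense set for more general $\chi$, and he conjectured that it stabilizes for every ordinary $p$. Burungale, He, Tian and Ye \cite{BHTY} determined it for all but finitely many $\nu$ of root number $+1$ when $\chi$ is self-dual, $F_\fl=\Q_\ell$ and $p\nmid6D_F$ is ordinary. At non-ordinary primes integrality is known in general \cite{KS}. The non-vanishing theorems known to us at such primes, due to Finis \cite{Fin} and to Burungale, He, Kobayashi and Ota \cite{BHKO}, concern self-dual characters of imaginary quadratic fields.

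We remove ordinarity and self-duality together, and we allow $\fl$ to have any degree. In \S\ref{S:sign} we attach to each $\nu$ of large conductor a sign $\ve(\nu)\in\tau(F_\fl^\times)$, which is always $+1$ if $\fl$ splits. For self-dual $\chi$, the root number of $\chi\nu$ is a constant times $\ve(\nu)$.

\begin{thmA}\label{T:A}
Let $\chi$, $p$ and $\fl\nmid p$ be arbitrary. For each $e\in\tau(F_\fl^\times)$ there is $\mu^e\in\Q\cup\{\infty\}$ with the following properties.
\begin{enumerate}
\item $v_p(\La(\chi\nu))\ge\mu^{\ve(\nu)}$ for all but finitely many $\nu\in\fX$.
\item Fix a large integer $r$. If $n$ is large and $\nu$ has conductor $\fl^n$, equality holds in {\rm(1)} for some member of $\nu\fX_{n-r}$. For each $e$, the characters of sign $e$ for which equality holds are Zariski dense.
\item If $F_\fl=\Q_\ell$, equality holds for all but finitely many $\nu$.
\item $\mu^e=\infty$ if and only if $\chi$ is self-dual and its twists of sign $e$ have root number $-1$.
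\end{enumerate}
\end{thmA}

\begin{thmA}\label{T:B}
Suppose that one of the following holds:
\begin{itemize}
\item[(R)] $\chi$ is self-dual and its twists of sign $e$ have root number $+1$;
\item[(N)] $\chi$ is not residually self-dual.
\end{itemize}
Then $\mu^e=\mu(\chi)+b$, where $b\in\Q$ depends only on the infinity type, on $\chi_p=\prod_{v|p}\chi_v$ and on $\chi_+$. In particular $b$ is independent of $\fl$ and $e$. We have $b=0$ if $p$ is unramified in $K$, $\chi$ is unramified at $p$, and
\begin{equation*}\tag{wt}k\le p-2,\qquad k+\kappa_\sg\le p\quad(\sg\in\Sigma).\end{equation*}
\end{thmA}

These theorems prove He's conjecture \cite[Conjecture 1.3]{He} and extend it to all $p$. Under (wt), they give (NV) in both cases of Hsieh's theorem for every CM type, ordinary or not. For $k=1$ and $\kappa=0$, the case of CM abelian varieties, (wt) only says that $p$ is odd.

Two natural strengthenings are false (Remark \ref{R:final}). Part (3) of Theorem \ref{T:A} can fail when $\fl$ has degree two, even under Hsieh's hypotheses. Also, $b>0$ for an imaginary quadratic field with $p$ inert and $\kappa=p$. We do not compute $b$ in general, and when $F_\fl\ne\Q_\ell$ we do not know that equality holds for a positive proportion of $\nu$.

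As in \cite{Hid04,Hsi}, we write the $L$-values as sums of values of an Eisenstein series at CM points, and shorten the sums by the averaging argument of Washington and Sinnott \cite{Sin}. At a non-ordinary prime these points are not dense modulo $p$, and the $q$-expansion no longer controls the values. We therefore measure a form by its least valuation on the $\fl$-adic Hecke orbit of a CM point. The required independence of CM points comes from Cornut and Vatsal \cite{CV} in the supersingular case. In all other cases we obtain it from a monodromy argument on Greenberg transforms, in the spirit of Edixhoven and Yafaev \cite{EY}. To show that $b=0$, we prove that a derivative of a non-zero form of small weight modulo $p$ vanishes on no Hecke orbit. Here we use Chai's idea \cite{Cha95} of specializing to a supersingular point and exploiting its automorphisms.

The first two sections fix notation, and \S\ref{S:CM} treats CM points. The Eisenstein series is constructed in \S\ref{S:ES} and evaluated in \S\ref{S:Ev}, where we prove Theorem \ref{T:A}(1)--(3). Forms of small weight are the subject of \S\ref{S:orb}, and the proofs are completed in \S\ref{S:end}.

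\section{Notation and definitions}
\subsection{}
Let $O$ and $R$ be the rings of integers of $F$ and $K$, let $\fd$ be the different of $F$, and put $\Nm=\Nm_{K/F}$. Let $\psi$ be the character of $\A_F/F$ with $\psi_\infty(x)=e^{2\pi i\Tr x}$. We give $O_v$ volume one. Fix embeddings of $\bar\Q$ in $\C$ and $\C_p$, and put $\FF=\bar\FF_p$ and $\breve\Z_p=W(\FF)$. Our convention is $\chi_\infty(x)=x^{k\Sigma+\kappa(1-c)}$, so $\chi_+|\cdot|^{-k}$ has finite order. On finite ideles $\chi$ takes values in a number field, and these are $p$-adic units on ideles trivial at $p$.

Choose $\vt\in K$ with $\vt^c=-\vt$, with $\operatorname{Im}\sg(\vt)>0$ for $\sg\in\Sigma$, and with
\[R_v+F_v=O_v\vt+F_v\qquad(v\mid p\fl).\]
The last condition holds automatically at almost all $v$. For large $n$, the order $R_n=O_\fl+\fl^nR_\fl$ equals $O_\fl+\fl^nO_\fl\vt$. Let $R^1_\fl$ be the group of elements of $R_\fl^\times$ of norm one.

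Identify $a\vt+b\in K$ with the row vector $(a,b)$. Then $G=\GL_{2/F}$ acts on $K$ on the right and contains $K^\times$, with $\det|_{K^\times}=\Nm$. It acts on functions by $(g\Phi)(x)=\Phi(xg)$. Put
\[a(\rho)=\mx{\rho}{0}{0}{\rho^{-1}},\qquad d(y)=\mx y001,\qquad n(b)=\mx1b01.\]

\subsection{}
Put $H=K^\times\A_{F,f}^\times$ and $V=\prod_{v\neq\fl}V_v$, where $V_v=K_v^\times$ if $v$ ramifies in $K$ and $V_v=R_v^\times$ otherwise. Let
\[C=\A_{K,f}^\times/HV,\qquad C_n=C/R_n^\times.\]
Since $K^\times/F^\times$ is discrete in $\A_{K,f}^\times/\A_{F,f}^\times$, we have
\begin{equation}\label{E:disc}H\cap VR_n^\times\subset\A_{F,f}^\times\quad\text{for large }n.\end{equation}
The torsion subgroup $\Delta$ of $C$ is finite, and $C/\Delta=\Gamma^-$.

\begin{lm}\label{L:Delta}
If $t\in\A_{K,f}^\times$ represents a non-trivial element of $\Delta$, then $t_\fl\notin K^\times F_\fl^\times$.
\end{lm}
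\begin{proof}
Otherwise we may assume $t_\fl=1$. Write a power of $t$ as $\gamma zu$ with $\gamma\in K^\times$, $z\in\A_{F,f}^\times$ and $u\in V$. The component at $\fl$ shows that $\gamma\in F$. Hence $t_v\in F_v^\times R_v^\times$ at all split $v$, and so $t\in HV$.
\end{proof}

\subsection{}\label{S:sign}
The map $y\mapsto\exp(y\vt)$ identifies a small ideal of $O_\fl$ with an open subgroup of $\Gamma^-$. On this ideal $\nu(\exp y\vt)=\psi_\fl(\beta y)$ for some $\beta=\beta(\nu)\in F_\fl$, and every $\beta$ occurs. If $\nu$ has conductor $\fl^n$ with $n$ large, then $\beta O_\fl=\fl^{-n}\fd^{-1}O_\fl$ and
\begin{equation}\label{E:beta}\nu(1+y\vt)=\psi_\fl(\beta y)\qquad(\val y\ge n/2).\end{equation}
We define $\ve(\nu)=\tau_\fl(\beta)$. Let $W$ denote the root number, and put $\chi^*=\chi|\cdot|_{\A_K}^{-1/2}$.

\begin{lm}\label{L:root}
If $\chi$ is self-dual, then $W(\chi^*\nu)=w\,\ve(\nu)$ for $\nu$ of large conductor, with $w$ independent of $\nu$. We have $w=W(\chi^*)$ if $\fl$ splits, or if $\fl\nmid2D_F$ is inert and $\chi_\fl$ is unramified.
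\end{lm}
\begin{proof}
At a split place, twisting multiplies the local root number by $\nu_v(-1,1)=1$. At a non-split $v\ne\fl$ we have $\nu_v=1$. Suppose that $\fl$ is non-split. Then $W(\nu_\fl)=\nu_\fl(\vt)$ by \cite[Theorem 3]{FQ}, and this is $1$ because $\Gamma^-$ is torsion-free. Deligne's formula for highly ramified twists \cite[Lemme 4.16]{Del73} and \eqref{E:beta} give
\begin{equation}\label{E:root}W(\chi_\fl^*\nu_\fl)=\chi_\fl^*(2\vt/\beta)\end{equation}
for any $\chi$. The lemma follows.
\end{proof}

\section{Hilbert modular forms and their derivatives}\label{S:HMF}
\subsection{}
Give $K$ the form $\langle(a,b),(a',b')\rangle=\Tr_{F/\Q}(ab'-a'b)$, which is integral on $R_p$. For $z$ in the product $\mathfrak h^\Sigma$ of upper half planes, it defines a $\Z_{(p)}$-polarization of $A_z=\C^\Sigma/\{az+b:(a,b)\in R\}$.

Fix compatible roots of unity of order prime to $p$. For a sufficiently small compact open $U\subset\SL_2(\Ap)$, let $X_U$ be the quasi-projective $\breve\Z_p$-scheme classifying the following data up to prime-to-$p$ isogeny:
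\begin{itemize}
\item an abelian scheme $A'$ of dimension $d$ with an action of $O$;
\item an $O$-linear $\Z_{(p)}$-polarization $\lambda$ with the same degree at $p$ as that of $A_z$;
\item a $U$-orbit of $F$-linear symplectic isomorphisms $\eta:K\otimes\A_f^{(p)}\to V^{(p)}A'$.
\end{itemize}
We represent a class by the $A'$ whose prime-to-$p$ Tate module is $\eta(R\otimes\hat\Z^{(p)})$. The $X_U$ form a tower of finite \'etale covers. Let $G^+$ be the group of $g\in G(\Ap)$ whose determinant is a totally positive $p$-adic unit of $F$. It acts on the tower by $\lambda\mapsto(\det g)\lambda$ and $\eta\mapsto\eta(\,\cdot\,g^{-1})$.

In characteristic zero, and also over $\breve\Z_p$ if $p$ is unramified in $F$, the de Rham bundle $\cH=H^1_{\rm dR}$ is a sum of rank two bundles $\cH_\sg$. Each has a Hodge line $\om_\sg$, and $\cH_\sg/\om_\sg\simeq\om_\sg^{-1}$. For $f$ of parallel weight $k$, the Gauss--Manin connection and the Kodaira--Spencer isomorphism give a section
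\[\nabla^\kappa f\quad\text{of}\quad\bigotimes_\sg\om_\sg^{k+\kappa_\sg}\otimes\Sym^{\kappa_\sg}\cH_\sg\]
\cite[Chapter II]{Kat78}. Reducing each $\cH_\sg$ modulo $\om_\sg$ turns it into
\begin{equation}\label{E:top}\pm\prod_\sg k(k+1)\cdots(k+\kappa_\sg-1)\cdot f.\end{equation}

\subsection{}
By a \emph{form} we mean a holomorphic Hilbert modular form of parallel weight $k$ on some congruence subgroup of $\SL_2(F)$, with algebraic Fourier coefficients. The action $\gamma f=f|_k\gamma^{-1}$ of $\SL_2(F)$ on forms extends to $\SL_2(\A_{F,f})$.

The variety $A=A_\vt$ has complex multiplication by $R$, and has good reduction over a number field. Define $\Omega_\infty$ by requiring $\Omega_{\infty,\sg}dz_\sg$ to generate the $p$-integral differentials on which $R$ acts by $\sg$. With $\delta_k^\kappa$ the Maass--Shimura operator, put
\[\Lambda(f)=(2\pi i/\Omega_\infty)^{k\Sigma+2\kappa}\,\delta_k^\kappa f(\vt).\]
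Let $\cN_\sg\subset\cH_\sg(A)$ be the line on which $R$ acts by $\sg c$. By \cite[2.4.5, 5.1.27]{Kat78}, $\Lambda(f)$ is, up to a fixed sign, the value of $\nabla^\kappa f$ at $A$ modulo the $\cN_\sg$, in the basis given by the $\Omega_{\infty,\sg}dz_\sg$.

Suppose that the level of $f$ at $p$ divides $p^a$. Let $Y_U\to X_U$ classify in addition an $O$-linear map $R/p^a\to A'[p^a]$ and a linear form on $\cH$. Let $L$ be a large finite extension of $\breve\Z_p[1/p]$, with uniformizer $\varpi$. We equip $A$ with its tautological level structures and with the linear form that kills the $\cN_\sg$ and takes a fixed large power of $p$ as its value on each $\Omega_{\infty,\sg}dz_\sg$. This is an $O_L$-point $x$ of the tower $(Y_U)$.

As a section of $\Sym\cH$, the derivative $\nabla^\kappa f$ is a regular function on the component of $Y_{U/L}$ through $x$. After rescaling it and extending by zero, we obtain a regular function $f^\natural$ on $Y_{U/L}$ with
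\begin{equation}\label{E:nat}f^\natural(x\cdot h)=\Lambda(hf)\qquad(h\in\SL_2(\Ap)).\end{equation}
Some multiple $p^jf^\natural$ is regular on $Y_{U/O_L}$.

\begin{lm}\label{L:rec}
The values $\Lambda(hf)$, for $h\in\SL_2(\Ap)$, lie in a bounded subset of $L$. Moreover, there is a continuous homomorphism $\varsigma\mapsto u_\varsigma\in R^1_\fl$ on an open subgroup of $\Gal(\bar\Q_p/\Q_p)$, independent of $f$, such that
\[\Lambda(hf)^\varsigma=\Lambda(u_\varsigma hf)\qquad(h\in\SL_2(F_\fl))\]
for all $\varsigma$ in a smaller open subgroup depending on $f$.
\end{lm}
\begin{proof}
The first assertion follows from \eqref{E:nat}. For the second, define $f$ and $A$, with its polarization, endomorphisms and linear form, over a finite extension of $\Q_p$. An element $\varsigma$ near the identity acts on the Tate module of $A$ by an element of $\hat R^\times$ near $1$. Write its $\fl$-component as $zu_\varsigma^{-1}$, with $z\in O_\fl^\times$ near $1$ and $u_\varsigma\in R_\fl^1$. The scalar $z$ and the components away from $\fl$ act trivially at the level of $f$. So $\varsigma$ takes $x\cdot h$ to $x\cdot u_\varsigma h$.
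\end{proof}

\section{CM points}\label{S:CM}
\subsection{}
Fix $m\ge1$. The Greenberg transform \cite{Gre} of $Y_U$ over $O_L/\varpi^m$ is an $\FF$-scheme $\bar Y_U$ of finite type with $\bar Y_U(\FF)=Y_U(O_L/\varpi^m)$. It maps to the special fibre of $Y_U$. The construction preserves products and closed immersions, and takes an \'etale map to the pull-back of its special fibre. So the $\bar Y_U$ form a tower of finite \'etale covers with an action of $G^+$. A congruence modulo $\varpi^m$ between regular functions on $Y_U^s$ defines a closed subset of $\bar Y_U^s$.

Let $y$ be an $\FF$-point of the tower, and let $A_y$ be its abelian variety over $\FF$. Embed $B_y=\End_F^0(A_y)^{\rm op}$ in $M_2(\Ap)$ through $\eta$. It is a totally definite quaternion algebra if $A_y$ is supersingular, and a CM quadratic extension of $F$ otherwise. A fixed power of $p$ times any endomorphism of $A_y$ lifts to the given deformation over $O_L/\varpi^m$ \cite[Lemma 1.1.3]{Kat81}. Hence there is $c_0$, independent of $y$, such that
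\begin{equation}\label{E:rig}y\cdot\gamma=y\quad\text{for all }\gamma\in1+p^{c_0}\End_O(A_y)\otimes\Z_{(p)}.\end{equation}

We need two facts about monodromy. Let $\cA$ and $\cA'$ be polarized abelian schemes of dimension $d$ with $O$-action over an irreducible $\FF$-variety, and let $\fq\nmid p$ be a prime of $F$. Monodromy will mean geometric monodromy.
\begin{itemize}
\item[(M1)] The Lie algebra of the monodromy group of $V_\fq\cA$, or of a sum of such representations, is semisimple \cite[1.3.9, 3.4.13]{Del80}.
\item[(M2)] If $V_\fq\cA$ has finite monodromy, the geometric generic fibre of $\cA$ is $O$-isogenous to an abelian variety defined over $\FF$. If the monodromy is open in $\SL_2(F_\fq)$, and $V_\fq\cA\simeq V_\fq\cA'$ as $F_\fq$-linear representations of an open subgroup, then the two geometric generic fibres are $O$-isogenous.
\end{itemize}
To see (M2), descend to a finitely generated field. In the first case, after a finite extension, $V_\fq\cA$ is isomorphic to $V_\fq$ of a closed fibre. In the second, the arithmetic Galois group acts on the line of geometric homomorphisms by a character. Its square is trivial because both determinants are cyclotomic. In both cases Tate's isogeny conjecture, proved in characteristic $p$ by Zarhin and Mori (see \cite{Zar}), gives over a finite extension an $O$-linear homomorphism that is bijective on $V_\fq$. It is an isogeny, since the rational Tate modules of its kernel have the same rank at all primes of $F$ not above $p$.

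\subsection{Independence}
\begin{thm}\label{T:ind}
Let $t_1,\dots,t_s\in K_\fl^\times$ be distinct modulo $K^\times F_\fl^\times$, let $f_1,\dots,f_s$ be forms, and let $\mu$ be real. Suppose that
\[v_p\Big(\sum_i\Lambda(h_if_i)\Big)>\mu\]
when $h_i=t_iua(\rho)t_i^{-1}$, for all $u\in R_\fl^1$ and all $\rho$ in an unbounded subset of $F_\fl^\times$. Then the inequality holds for all $(h_i)\in\SL_2(F_\fl)^s$.
\end{thm}
\begin{proof}
Choose $j$ and $m$ so that the $p^jf_i^\natural$ are regular and the inequality reads $\sum_ip^jf_i^\natural(x\cdot h_i)\equiv0\bmod\varpi^m$. Fix a small level away from $\fl$.

Suppose first that $B=B_x$ is a quaternion algebra. By \eqref{E:rig}, there is a compact open subgroup $\cU^{(\fl)}\cU_\fl$ of $\hat B^\times$ such that the functions $p^jf_i^\natural(x\cdot h)\bmod\varpi^m$ are left invariant under the norm one elements of $B\cap\cU^{(\fl)}$. They are also right invariant under an open subgroup.

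We use the following case of \cite[Corollary 2.10]{CV}, which rests on Ratner's theorem. Let $\cU'\subset\hat B^\times$ be compact open and let $|\rho|$ be large. As $u$ runs through $\A_{K,f}^\times\cap\cU'$, the classes of $(t_iua(\rho))_i$ in $(B^\times\backslash\hat B^\times/\cU')^s$ include the class of every $(g_i)$ in which $g_i$ has reduced norm $\Nm t_i$. Given $(h_i)$, we can therefore solve
\[t_iua(\rho)=\gamma_ih_it_iw_i,\qquad u\in K_\fl^\times\cap\cU'_\fl,\quad\gamma_i\in B^\times\cap\cU'^{(\fl)},\quad w_i\in\cU'_\fl.\]
The reduced norm of $\gamma_i$ is a unit of $O$. If $\cU'$ is small, it is the square of a unit close to $1$ in $\hat O^\times$, because subgroups of finite index in $O^\times$ are congruence subgroups \cite{Che}. Divide $\gamma_i$, $u$ and $w_i$ by the square roots near $1$ of their norms. The equation is preserved, and the theorem follows in this case.

From now on $B_x=K$. Let $\bar Y$ be the limit of the tower at $\fl$. Let $\SL_2(F_\fl)^s$ act on $\bar Y^s$ by $(y_i)*(h_i)=(y_i\cdot t_ih_it_i^{-1})$, and embed $\SL_2(F_\fl)$ diagonally.

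\emph{Step 1: a limit set.} Put $\Xi_\rho=(x,\dots,x)*R^1_\fl a(\rho)$, with $\rho$ in the given set, and
\[Z=\bigcap_M\overline{\bigcup_{|\rho|\ge M}\Xi_\rho}.\]
At each finite level the corresponding intersection is attained for large $M$. Since the transition maps are finite, $Z$ is the inverse limit of these sets and maps onto each of them. The congruence holds on $Z$.

For $b\in F_\fl$ and $|\rho|$ large, $u_\rho=\exp(b\rho^{-2}\vt)$ lies in $R^1_\fl$, and $a(\rho)^{-1}u_\rho a(\rho)$ tends to $\mx10b1$. So at each finite level $\Xi_\rho*\mx10b1$ and $\Xi_\rho$ have the same image for large $|\rho|$. Hence $Z$ is stable under the diagonally embedded group $N$ of lower unipotent matrices.

Fix a level $U_0\subset\SL_2(F_\fl)^s$. Let $Z^{\max}$ be the set of points of $Z$ of maximal transcendence degree. It is stable under $N$ and meets only finitely many $U_0$-orbits. Choose $\zeta\in Z^{\max}$, with stabilizer $\cG$. It lies over the generic point of an irreducible component $Z_1$ of the image of $Z$ at level $U_0$. The group $\cG\cap U_0$ is the $\fl$-adic monodromy group of the $s$ abelian schemes $\cA_i$ on $Z_1$. Let $\fs\subset\mathfrak{sl}_2(F_\fl)^s$ be its Lie algebra over $\Q_\ell$.

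By (M1), $\fs$ is semisimple. So $\cG$, which normalizes $\fs$, multiplies a generator $\xi$ of $\bigwedge^{\dim\fs}\fs$ by $\pm1$. The group $N$ is covered by finitely many sets $\cG gU_0$. Hence the polynomial map $n\mapsto\Ad(n^{-1})\xi$ on $N$ is bounded, and therefore constant. Thus $N$ normalizes $\fs$.

\emph{Step 2: isogenies.} An isogeny between geometric generic fibres specializes to isogenies of bounded degree over a dense open subset of $Z_1$. That subset meets the image of $\Xi_\rho$ for arbitrarily large $|\rho|$. At the point given by $ua(\rho)$, the $\fl$-adic Tate module of $\cA_i$ is $R_\fl t_ia(\rho)^{-1}u^{-1}t_i^{-1}$. It is commensurable, with bounded indices, with
\[\rho\,u^{-1}t_i^{-1}R_n,\qquad n=-2\val\rho.\]
So the conductor of its endomorphism ring tends to infinity, and $\cA_i$ is not generically $O$-isogenous to a constant variety.

Now let $i\ne j$. An $O$-isogeny $\cA_i\to\cA_j$ of bounded degree at such a point is an element $\gamma\in K^\times$ of bounded norm, integral away from $\fl$, with $\gamma t_j/t_i\in\ell^{-c_1}R_n$ for a constant $c_1$. Up to $O^\times$ only finitely many $\gamma$ can occur. If they occurred for infinitely many $n$, one of them would satisfy $\gamma t_j/t_i\in F_\fl$, contrary to hypothesis. So $\cA_i$ and $\cA_j$ are not generically $O$-isogenous.

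\emph{Step 3: the monodromy is open.} By Step 2 and (M2), each projection $\fs_i$ of $\fs$ is non-zero. Being semisimple, it contains a matrix that is not lower triangular. It is normalized by $F_\fl\mathbf e$, where $\mathbf e=\mx0010$. Bracketing this matrix twice with $F_\fl\mathbf e$ gives $F_\fl\mathbf e\subset\fs_i$. Bracketing once then gives all diagonal matrices, and bracketing with those gives $\fs_i=\mathfrak{sl}_2(F_\fl)$.

Each projection is thus injective on exactly one simple factor of $\fs$. Suppose that $i\ne j$ give the same factor. Then the projection to the pair $(i,j)$ is the graph of a $\Q_\ell$-automorphism $\phi$ of $\mathfrak{sl}_2(F_\fl)$. As $N$ normalizes the graph, $\phi$ fixes $F_\fl\mathbf e$ pointwise. Since $\phi$ is semilinear over the centroid $F_\fl$, it is $F_\fl$-linear, and so it is conjugation by an element of $G(F_\fl)$. By (M2) this contradicts Step 2. Hence $\fs=\mathfrak{sl}_2(F_\fl)^s$.

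It follows that $\cG$ is open and that $Z^{\max}$ is finite. The divisible group $N$ then fixes $\zeta$. The intersection of $\cG$ with each factor is open and normalized by $N$, so it is all of $\SL_2(F_\fl)$. Therefore the closure of $\zeta$ is stable under $\SL_2(F_\fl)^s$. It maps onto $Z_1$, so it meets the orbit of $(x,\dots,x)$, and hence contains it. This proves the theorem.
\end{proof}

\subsection{Comparison of Hecke orbits}
For a form $f$ put
\[\|f\|=\inf_{h\in\SL_2(F_\fl)}v_p(\Lambda(hf)).\]

\begin{prop}\label{P:cmp}
\begin{enumerate}
\item For $a\in\bar\Q$ and any prime $\fl\nmid p$, the infimum of $v_p(\Lambda(hf)-a)$ over $\SL_2(F_\fl)$ equals its infimum over $\SL_2(\Ap)$. In particular $\|\cdot\|$ is independent of $\fl$ and invariant under $\SL_2(\Ap)$.
\item If $\|f\|<\infty$ and $\alpha\in F$ is totally positive and close enough to $1$ at $p$, then $\|f(z/\alpha)\|=\|f\|$.
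\end{enumerate}
\end{prop}
\begin{proof}
We work in the full tower $\varprojlim\bar Y_U$. Let $Z(y)$ be the closure of $y\cdot\SL_2(F_\fl)$. It suffices to show, for each $m$, that $Z(x)$ is stable under every $g\in G^+$ with $\det g\in(1+p^{c_0}O_p)^2$. Indeed, (1) then follows from \eqref{E:nat}. Part (2) follows because the function attached to $f(z/\alpha)$ is a $p$-adic unit times the translate of $f^\natural$ by $d(\alpha)$.

As $\SL_2(F_\fl)$ is normal in $G^+$, the elements $\gamma$ in \eqref{E:rig} stabilize $Z(y)$. If $B_x$ is a quaternion algebra, the claim follows from strong approximation and the fact that totally positive elements are reduced norms.

Otherwise consider any $y$ for which $B_y$ is a field. Steps 1--3 above, with $s=1$ and $B_y$ in place of $K$, show that $Z(y)$ is irreducible with open $\fl$-adic monodromy. Let $\cG_y$ be its stabilizer in $\SL_2(\Ap)$. It is closed, and $\cG_y\cap U$ is the monodromy group at level $U$. For every $\fq\nmid p$, the Lie algebra $\fs_\fq$ of the $\fq$-adic monodromy is semisimple and non-zero, by (M1) and (M2).

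(a) \emph{If $\fs_\fq=\mathfrak{sl}_2(F_\fq)$ and $\fq$ splits in $B_y$, then $\SL_2(F_\fq)\subset\cG_y$.} For any level $U^{(\fq)}$ away from $\fq$, the projection of $\cG_y\cap U^{(\fq)}\SL_2(F_\fq)$ to $\SL_2(F_\fq)$ is open. By \eqref{E:rig} it contains a hyperbolic element, coming from a $\fq$-unit of $B_y$ of norm one. So the projection is onto. Now shrink $U^{(\fq)}$.

(b) \emph{$\cG_y\cap\SL_2(F_\fq)$ is open for every $\fq$.} Statement (a) applies to all primes of degree one that split in $B_y$. Every ray class of $B_y$ contains infinitely many primes of degree one. So an element of $B_{y,\fq}^\times$, regarded as a finite idele, can be approximated away from one such prime by elements $\delta\in B_y^\times$. Applying \eqref{E:rig} to $\delta/\bar\delta$, we see that $\cG_y$ contains the norm one torus of $B_{y,\fq}$. Thus the Lie algebra of $\cG_y\cap\SL_2(F_\fq)$ contains an $F_\fq$-line. Its largest $F_\fq$-subspace is normalized by $F_\fq\fs_\fq=\mathfrak{sl}_2(F_\fq)$, and hence is everything.

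Let $Q$ be a non-empty finite set of primes not above $p$. By (b), the monodromy of $Z(x)$ is open in $\prod_{\fq\in Q}\SL_2(F_\fq)$. By the Chebotarev theorem, there is a dense set of $y\in Z(x)$ whose Frobenius has, on each $V_\fq$ with $\fq\in Q$, eigenvalues in $F_\fq$ whose ratio is not a root of unity. For these $y$, the algebra $B_y$ is a field split at $Q$. By (a) and (b), $y\cdot\SL_2(F_\fq)\subset Z(y)\subset Z(x)$ for $\fq\in Q$. Hence $\cG_x=\SL_2(\Ap)$.

Finally let $\alpha=\det g$, and let $Q$ contain the places at which $\alpha$ is not a norm from $K$. For $y$ as above, the quaternary form $\Nm_{B_y/F}-\alpha\Nm_{K/F}$ is isotropic at every place. The Hasse--Minkowski theorem and weak approximation give $\gamma'\in B_y^\times$ and $\gamma\in K^\times$, close at $p$ to $\sqrt\alpha$ and $1$, with $\det\gamma'=\alpha\det\gamma$. Then $g\in\gamma'\SL_2(\Ap)\gamma^{-1}$, so $y\cdot g\in Z(x)\gamma^{-1}=Z(x)$. By density $Z(x)g\subset Z(x)$, and the same holds for $g^{-1}$.
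\end{proof}

\section{Construction of the Eisenstein series}\label{S:ES}
\subsection{}
Let $\Phi$ be a $\bar\Q$-valued Schwartz function on $\A_{K,f}$ with integral zero, such that $u\Phi=\chi(u)^{-1}\Phi$ for $u\in\hat O^\times$. Let $w$ run over ideles representing the class group of $F$. Hecke's series
\[E(\Phi)(z)=\frac{\Gamma(k)^d}{(-2\pi i)^{kd}}\sum_w\chi(w)\sum_{(a,b)\in K^\times/O^\times}\frac{\Phi(wa,wb)}{(az+b)^{k\Sigma}\,|(az+b)^\Sigma|^{2s}}\bigg|_{s=0}\]
is a form, and $\Phi\mapsto E(\Phi)$ commutes with $\SL_2(\A_{F,f})$ (cf.\ \cite[Chapter III]{Kat78}). We write $\Lambda(\Phi)$ and $\|\Phi\|$ for $\Lambda(E(\Phi))$ and $\|E(\Phi)\|$. Differentiating term by term gives
\begin{equation}\label{E:Lam}
\Lambda(\Phi)=\pm\frac{\pi^\kappa\Gamma_\Sigma(k\Sigma+\kappa)}{(\operatorname{Im}\vt)^\kappa\,\Omega_\infty^{k\Sigma+2\kappa}}\sum_{h\in H/\hat O^\times}\Phi(h)\chi(h)|h|^s\bigg|_{s=0}.
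\end{equation}
In particular $\chi(h)\Lambda(h\Phi)=\Lambda(\Phi)$ for $h\in H$.

Let $\Phi=\otimes\Phi_v$. Substituting $b=ay$ and applying Poisson summation in $y$, we find that the Fourier coefficient at a totally positive $\alpha$ is
\begin{equation}\label{E:FC}
D_F^{-1/2}\Nm_{F/\Q}(\alpha)^{k-1}\prod_v\cW_v(\alpha),\qquad
\cW_v(\alpha)=\sum_{a\in F_v^\times/O_v^\times}\chi(a)\int_{F_v}\Phi_v(a,ay)\psi_v(-\alpha y)\,dy.
\end{equation}
The constant term vanishes if $\Phi(0,b)=0$ and $\int\Phi(a,b)\,db=0$ identically. Replacing $\Phi_v$ by $n(b)\Phi_v$ multiplies $\cW_v(\alpha)$ by $\psi_v(b\alpha)$. Replacing it by $d(y)\Phi_v$ changes $\cW_v(\alpha)$ to $\chi(y)^{-1}|y|\,\cW_v(\alpha y)$.

\subsection{The choice of local functions}
For $v\nmid p$ and $r\ge1$ put
\[\Phi_v^r(a,b)=\chi(a)^{-1}\psi_v(b/a)\,\mathbf 1_{O_v^\times}(a)\,\mathbf 1_{\varpi_v^{-r}\fd^{-1}O_v}(b).\]
The corresponding $\cW_v$ is a $p$-adic unit times the characteristic function of $1+\varpi_v^rO_v$. Take $\Phi_\fl=\Phi_\fl^r$. For $v\ne\fl$ we make the following choice.
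\begin{itemize}
\item If $v$ is unramified in $K$, let $\Phi_v=\otimes_{w|v}\Phi_w$. Here $\Phi_w=\mathbf 1_{R_w}$ if $\chi_w$ is unramified, and $\Phi_w=\chi_w^{-1}\mathbf 1_{R_w^\times}$ otherwise.
\item If $v$ is ramified in $K$, let $\Phi_v$ be $\chi_v^{-1}$ on $R_w^\times\cup\varpi_wR_w^\times$, and zero elsewhere.
\end{itemize}
From now on $\Phi$ denotes the product of these functions. The forms $E(d(y)\Phi)$ have no constant term.

If $K$ and $\chi$ are unramified at $v\ne\fl$, put $\theta_v=\chi(\varpi_v)|\varpi_v|^{-1}$. If moreover $v\nmid\fd$ and $R_v=O_v\vt+O_v$, then \eqref{E:FC} gives
\begin{equation}\label{E:sph}\cW_v(\alpha)=\sum_{j=0}^{\val\alpha}\theta_v^j.\end{equation}
For $v\nmid p\fl$ put $w_v(\alpha)=v_p(\cW_v(\alpha))$. The following lemma sharpens the Fourier inversion argument of \cite[\S6]{Hsi}.

\begin{lm}\label{L:loc}
Let $v\nmid p\fl$. The minimum of $w_v$ on $F_v^\times$ is $\mu_p(\chi_v)$ if $v$ is non-split and $K$ or $\chi$ is ramified at $v$. Otherwise it is $0$.
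\end{lm}
\begin{proof}
If $K$ and $\chi$ are unramified at $v$, then $\Phi_v$ is a translate of $\mathbf 1_{O_v^2}$ by some $n(b)d(y)$. The sum in \eqref{E:FC} is then geometric, with terms that are $p$-adic units, and for suitable $\alpha$ it has a single term.

In the other cases $\Phi_v(0)=0$, and $\cW_v$ is the restriction to $F_v^\times$ of the Fourier transform of the locally constant function
\[\varphi(y)=\sum_a\chi(a)\Phi_v(a(\vt+y)).\]
Since $v\nmid p$, the Fourier transform preserves $p$-integrality. It identifies the integral test functions on $F_v^\times$ with the integral test functions on $F_v$ of total integral zero. The latter are spanned by differences of characteristic functions of small balls of equal radius. Hence
\[\min w_v=\inf_{y,y'}v_p(\varphi(y)-\varphi(y')).\]
If $v$ splits, the values of $\varphi$ are $0$ or $p$-adic units, and both occur. If $v$ is non-split, then $\varphi(y)=\chi_v^{-1}(\vt+y)$. Letting $y$ and $y'$ tend to infinity shows that the closed group generated by the quotients $(\vt+y)/(\vt+y')$ contains $F_v^\times$. It then contains every $\vt+y$, so it is $K_v^\times$. This proves the lemma.
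\end{proof}

\section{Evaluation of Eisenstein series at CM points}\label{S:Ev}
\subsection{}
For $t\in\A_{K,f}^\times$ and $g\in G(F_\fl)$ put $D(t,g)=\chi(t)\Lambda(tg\Phi)$. This depends only on the class of $t$ in $C$. Invariance under $H$ and under the $R_v^\times$ is clear. For ramified $v\ne\fl$, we have
\[\chi(\varpi_w)\varpi_w\Phi_v-\Phi_v=\chi(\varpi_v)\varpi_v\Phi'-\Phi',\qquad\Phi'=\chi_v^{-1}\mathbf 1_{\varpi_wR_w^\times},\]
and $\Lambda$ kills such a difference because $\varpi_v\in H$. We also have
\begin{equation}\label{E:D}
D(tu,g)=\chi(u)D(t,ug),\qquad D(t,gn(b))=\psi_\fl(b)D(t,g)
\end{equation}
for $u\in K_\fl^\times$ and $b\in\fl^{-r}\fd^{-1}O_\fl$.

Both $C/K_\fl^\times$ and $G(F_\fl)/F_\fl^\times\SL_2(F_\fl)$ are finite. So each $D(t,g)$ is the product of a value of $\chi$ that is a $p$-adic unit and a number $\Lambda(hf)$, with $h\in\SL_2(F_\fl)$ and $f$ in a finite set of forms. By Lemma \ref{L:rec}, the following minimum exists in $\Q\cup\{\infty\}$:
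\[m_r(e)=\min\{v_p(D(t,g)):t\in C,\ \tau_\fl(\det g)=e\}.\]

\begin{prop}\label{P:ev}
Let $\nu$ have conductor $\fl^n$, with $n$ large in terms of $r$. Put $\beta=\beta(\nu)$ and $g_\beta=\mx0{-\beta}10$. For every $\nu'\in\nu\fX_{n-r}$,
\[\sum_{t\in C_{n-r}}\nu'(t)D(t,g_\beta)=c_\chi\La(\chi\nu'),\qquad c_\chi=\pm(\operatorname{Im}\vt)^{-\kappa}\prod_vL(0,\chi_v)^{-1}\ne0,\]
where $v\ne\fl$ runs over the places ramified in $K$.
\end{prop}
\begin{proof}
By \eqref{E:beta}, $g_\beta\Phi_\fl^r=(\chi\nu')^{-1}\mathbf 1_{R_{n-r}^\times}$. Give $V'=R_{n-r}^\times\prod_{v\ne\fl}R_v^\times$ volume one. Tate's integral of $g_\beta\Phi$ against $\chi\nu'|\cdot|^s$ over $\A_{K,f}^\times$ is then
\[L^{(\fl)}(s,\chi\nu')\prod_v(1+|\varpi_v|^s)L(s,\chi_v)^{-1},\]
with $v$ as in the statement. By \eqref{E:disc}, it is also the sum over $t\in\A_{K,f}^\times/HV'$ of $\chi\nu'(t)|t|^s$ times the series in \eqref{E:Lam} for $tg_\beta\Phi$. At $s=0$ the summand factors through $C_{n-r}$. By \eqref{E:disc} again, the kernel of the map to $C_{n-r}$ has order $\prod_v2$. Finally $c_\chi\ne0$, because $\chi(\varpi_w)$ has complex absolute value less than one.
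\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{T:A}(1)--(3)]
Let $r$ be so large that $1+\fl^rO_\fl$ consists of norms. Then $\ve$ is constant on $\nu\fX_{n-r}$. For large $n$, Proposition \ref{P:ev} gives
\begin{equation}\label{E:low}v_p(c_\chi\La(\chi\nu'))\ge m_r(\ve(\nu))\qquad(\nu'\in\nu\fX_{n-r}).\end{equation}

Suppose that the inequality is strict on the whole coset for infinitely many $\nu$ of sign $e$. In particular $m_r(e)$ is finite. The group $\fX_{n-r}$ has $\ell$-power order, and $\Delta$ injects into $C_{n-r}$ for large $n$. So Fourier inversion gives
\begin{equation}\label{E:short}v_p\Big(\sum_{\delta\in\Delta}D(t\delta,g_\beta)\Big)>m_r(e)\qquad(t\in C).\end{equation}
After passing to a subsequence we have $\beta=\beta_0\rho^2$, with $\beta_0$ fixed and $|\rho|\to\infty$. Then $g_\beta=\rho\,a(\rho)g_{\beta_0}$.

Fix $t$ and ideles representing the classes $t\delta$. Let $t_\delta$ be their $\fl$-components, and put $f_\delta=\chi(t\delta)E(t\delta g_{\beta_0}\Phi)$. Then
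\[D(t\delta,hg_{\beta_0})=\Lambda(t_\delta ht_\delta^{-1}f_\delta)\qquad(h\in\SL_2(F_\fl)).\]
By Lemma \ref{L:Delta}, by \eqref{E:D}, and by \eqref{E:short} applied to $tu$ with $u\in R^1_\fl$, the hypotheses of Theorem \ref{T:ind} hold. Varying only the term with $\delta=1$, we obtain
\[v_p\big(D(t,hg_{\beta_0})-D(t,h'g_{\beta_0})\big)>m_r(e)\qquad(h,h'\in\SL_2(F_\fl)).\]
Take $h'g_{\beta_0}=hg_{\beta_0}n(b)$, with $b$ as in \eqref{E:D} and $\psi_\fl(b)\ne1$. Since $1-\psi_\fl(b)$ is a $p$-adic unit, we get $v_p(D(t,hg_{\beta_0}))>m_r(e)$ for all $t$ and $h$. But every $g$ with $\tau_\fl(\det g)=e$ lies in $K_\fl^\times\SL_2(F_\fl)g_{\beta_0}$. This contradicts the definition of $m_r(e)$.

So for large $n$ equality occurs in \eqref{E:low} on each coset. Consequently
\begin{equation}\label{E:mu}\mu^e:=m_r(e)-v_p(c_\chi)\end{equation}
is the lower limit of $v_p(\La(\chi\nu))$ over the characters of sign $e$, and does not depend on $r$. This proves (1) and the first assertion of (2).

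Suppose that the characters of sign $e$ with valuation $\mu^e$ are not Zariski dense. The torsion points of a proper closed subset of a torus lie in finitely many proper algebraic subgroups \cite{Lau}. So there are finitely many small $y_i\in F_\fl^\times$ such that each of these characters is trivial on some $\exp(y_i\vt)$. Choose $\beta_0$ of sign $e$ and a large $r$ so that no $\Tr_{F_\fl/\Q_\ell}(\beta y_i)$ vanishes for $\beta\in\beta_0(1+\fl^rO_\fl)$. If $\beta(\nu)=\ell^{-2j}\beta_0$ with $j$ large, every member of $\nu\fX_{n-r}$ is non-trivial on every $\exp(y_i\vt)$. This contradiction completes the proof of (2).

For (3), first fix one value of $r$. By Lemma \ref{L:rec}, there is a finite extension $L_0/\Q_p$, containing $c_\chi$ and the $\ell^r$-th roots of unity, such that $D(t,g)^\varsigma=D(tu_\varsigma,g)$ for all $\varsigma$ fixing $L_0$. Proposition \ref{P:ev} gives
\[\La(\chi\nu)^\varsigma=\nu^\varsigma(u_\varsigma)^{-1}\La(\chi\nu^\varsigma).\]
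So conjugates over $L_0$ give the same valuation. Choose a large $r'$ such that the image of the $\ell$-adic cyclotomic character of $L_0$ contains $1+\ell^{r'}\Z_\ell$. If $F_\fl=\Q_\ell$ and $n$ is large, then $\nu\fX_{n-r'}=\{\nu^j:j\equiv1\bmod\ell^{r'}\}$ consists of such conjugates. Thus (3) follows from (2).
\end{proof}

\section{Non-vanishing of modular forms on Hecke orbits}\label{S:orb}
\subsection{}
In this section $p$ is unramified in $F$ and (wt) holds, so $p$ is odd. Then $X_U$ is smooth with geometrically irreducible fibres \cite{Rap}. Put $X=X_U\otimes\FF$. The bundle $\om=\otimes_\sg\om_\sg$ is ample on the minimal compactification, which adds finitely many cusps \cite{Cha90}.

Identify $\Sigma$ with the set of homomorphisms $O\to\FF$. Let $\sg^+=\sg^p$, and let $\sg\mapsto\sg^-$ be the inverse permutation. We recall the following from \cite{GO}. The partial Hasse invariant $h_\sg$ is a section of $\om_{\sg^-}^p\otimes\om_\sg^{-1}$. On its zero locus $\om_\sg$ is the image of Frobenius, so that
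\begin{equation}\label{E:GO}\om_\sg\simeq\om_{\sg^-}^{-p}\quad\text{where }h_\sg=0.\end{equation}
For $T\subset\Sigma$, the common zero scheme $X_T$ of the $h_\sg$ with $\sg\in T$ is smooth of codimension $|T|$, and it is proper if $T\ne\emptyset$. The points of $X_\Sigma$ are the superspecial points.

Let $P\to X$ classify families of lines $\cN_\sg\subset\cH_\sg$. For a modular form $f$ of weight $k$ on $X$, let $s_f$ be the section of
\[\mathcal E=\bigotimes_\sg\om_\sg^{k+\kappa_\sg}\otimes(\cH_\sg/\cN_\sg)^{\kappa_\sg}\]
on $P$ induced by $\nabla^\kappa f$.

\begin{thm}\label{T:orb}
If $s_f$ vanishes on the $\SL_2(F_\fl)$-orbit of one $\FF$-point of the tower over $P$, then $f=0$.
\end{thm}

We begin with two lemmas. The first is related to the results of \cite{DK} on weights on the strata $X_T$. The second follows \cite{Cha95}.

\begin{lm}\label{L:ssp}
If $f$ vanishes at every superspecial point, then $f=0$.
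\end{lm}
\begin{proof}
Let $e_\sg=c_1(\om_\sg)$, with rational coefficients. The Hodge and conjugate filtrations give $c_2(\cH_\sg)=-e_\sg^2=-p^2e_{\sg^-}^2$, whence $e_\sg^2=0$.

We show by descending induction on $T$ that $f$ vanishes on $X_T$. Let $X'$ be a component of $X_T$, of dimension $s>0$. By induction, $f|_{X'}$ is divisible by $\prod_{\sg\notin T}h_\sg$. If $T=\emptyset$, the quotient has negative parallel weight $k-p+1$, so it is zero.

Let $T\ne\emptyset$. For $\sg\notin T$, let $n\ge1$ be least with $\sg^{p^n}\notin T$, and put $y_\sg=(-1)^{n-1}e_\sg$. By \eqref{E:GO}, on $X'$ we have $e_{\sg^{p^j}}=(-p)^je_\sg$ for $j<n$, and the classes belonging to a Frobenius orbit contained in $T$ vanish. Hence
\[c_1(\om)=\sum_{\sg\notin T}a_\sg y_\sg,\qquad\sum_{\sg\notin T}(pe_{\sg^-}-e_\sg)=\sum_{\sg\notin T}b_\sg y_\sg,\]
where $a_\sg=(p^n-(-1)^n)/(p+1)$ and $b_\sg=p^n+(-1)^n$. In all cases $b_\sg\ge(p-1)a_\sg$. Since $y_\sg^2=0$, the quotient is a section of a line bundle whose degree with respect to $\om$ is
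\[\frac{c_1(\om)^s\cdot X'}{s}\sum_{\sg\notin T}\Big(k-\frac{b_\sg}{a_\sg}\Big)<0.\]
So the quotient is zero.
\end{proof}

\begin{lm}\label{L:ss}
A non-empty closed subset $Z\subset X$ that is stable under the Hecke correspondences from $\SL_2(F_\fl)$ contains a supersingular point.
\end{lm}
\begin{proof}
Take $T$ maximal with $Z'=Z\cap X_T\ne\emptyset$. If $T\ne\emptyset$, then $Z'$ is proper and $\om_\sg\simeq\om_{\sg^-}^{\pm p}$ on it for all $\sg$, so $\om$ is torsion on $Z'$. If $T=\emptyset$, the Hasse invariant trivializes $\om^{p-1}$ on the closure of $Z'$ in the minimal compactification. In both cases $Z'$ is finite, by ampleness.

Let $y\in Z'$, and let $\pi$ be a power of Frobenius that is central in $\End^0(A_y)$. As the orbit of $y$ is finite, a fixed multiple of $\pi$ preserves the Tate module of each of its members. So the $\SL_2(F_\fl)$-conjugates of $\pi$ are bounded. Hence $\pi\in F$, and $A_y$ is supersingular.
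\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{T:orb}]
Let $Z$ be the set of points of the tower on whose $\SL_2(F_\fl)$-orbit $s_f$ vanishes. It is the inverse image of a non-empty closed subset of $P$. As $P\to X$ is proper, Lemma \ref{L:ss} shows that $Z$ contains a supersingular point. Fix a superspecial point $y\in X$. By Lemma \ref{L:ssp}, it suffices to prove that $f(y)=0$.

\emph{Step 1: lattices.} Let $D=\bigoplus D_\sg=H^1_{\rm cris}(A_y/\breve\Z_p)$, and put $D'_\sg=\sF D_{\sg^-}=\sV D_{\sg^+}$. A \emph{configuration} $(M,\cN)$ consists of a self-dual Dieudonn\'e lattice $M=\bigoplus M_\sg$ in $D[1/p]$ and lines $\cN_\sg\subset M_\sg/p$. Its Hodge lines are $\om_\sg=\sV M_{\sg^+}/pM_\sg$.

A configuration and a level structure on $A_y$ determine a point of the tower over $P$. Let $B^1$ be the group of norm one elements of $B_y$. By strong approximation for $B^1$ with respect to $\fl$, whether this point lies in $Z$ is independent of the level structure, and depends only on the $B^1(F\otimes\Q_p)$-orbit of the configuration. If it does lie in $Z$, we call the configuration \emph{null}.

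Null configurations exist. Indeed, any two supersingular points are $F$-linearly isogenous, by the Skolem--Noether theorem. Their polarizations then differ by a totally positive element of $F$, which is a reduced norm from $B_y$.

In the tree of lattice classes in $D_\sg[1/p]$, the lattices $D_\sg$ and $D'_\sg$ span an edge, and $\sF$ and $\sV$ respect these edges. Let $\delta_\sg$ be the distance from $M_\sg$ to the edge. Let $M_\sg^\flat\subset M_\sg$ be the neighbour in the direction of the edge, or the other end of the edge if $\delta_\sg=0$. Every other neighbour is at distance $\delta_\sg+1$. The lattices $\sF M_{\sg^-}$ and $\sV M_{\sg^+}$ are neighbours of $M_\sg$, at distances $\delta_{\sg^-}$ and $\delta_{\sg^+}$ from the edge. On $\PP(M_\sg/p)$ choose a coordinate in which $M_\sg^\flat/pM_\sg$ is $\infty$. Consider the statement
\begin{itemize}
\item[$(*_j)$] there is a null configuration with all $\delta_\sg\le j$, and with $\cN_\sg=\om_\sg$ whenever $\delta_\sg=j$.
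\end{itemize}
It holds for large $j$. In $(*_0)$, self-duality forces $M=D$, and then $f(y)=0$ by \eqref{E:top} and (wt). It remains to deduce $(*_j)$ from $(*_{j+1})$.

\emph{Step 2: a family.} Let $(M,\cN)$ be as in $(*_{j+1})$, and put
\[I=\{\sg:\delta_\sg=j+1\},\qquad J=\{\sg:\delta_\sg=j\},\qquad J'=\{\sg:\sg^+\in I\}.\]
For $\sg\in I$ we have $\sF M_{\sg^-}=\sV M_{\sg^+}=M_\sg^\flat$, so $\sg^\pm\in J$. Thus $J'\subset J$. For $\sg\in J$, the line $\om_\sg$ differs from $\infty$ exactly when $\sg\in J'$.

For $u\in(\PP^1)^J$ we define a configuration as follows. For $\sg\in J$, replace $\cN_\sg$ by $\cN_\sg+u_\sg$, where $\infty+u_\sg=\infty$. For $\sg\in J'$, change $M_{\sg^+}$ so that $\om_\sg$ becomes $\om_\sg+u_\sg$, and take $\cN_{\sg^+}$ to be the new $\om_{\sg^+}$. Leave everything else unchanged. At $u=(\infty,\dots,\infty)$ the conditions on $\delta_\sg$ and $\cN_\sg$ in $(*_j)$ hold. We shall show that all these configurations are null.

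They come from a morphism $(\PP^1)^J\to P$, at every level, by Moret-Bailly's construction \cite{MB}. Let $A''$ be the abelian variety whose lattice is obtained from $M$ by replacing $M_\sg$ by $p^{-1}M_\sg^\flat$ for $\sg\in I$. For $\sg\in J'$, the $\sg$-part of its Lie algebra is dual to $M_\sg/p$, and the $\sg^+$-part is zero. So the annihilator of $\om_\sg+u_\sg$ is the Lie algebra of a family of subgroups $\alpha_p$. The quotient of $A''$ by these subgroups has the required lattices. The quasi-polarization is a prime-to-$p$ polarization on each fibre, and hence on the family, since the base is reduced.

In this family $\cH_\sg$ is constant for $\sg\notin I$. For $\sg\in J\smallsetminus J'$, the bundle $\mathcal E$ therefore has degree at most $\kappa_\sg\le p-1$ in $u_\sg$. For $\sg\in J'$, the bundle $\om_\sg$ has degree $-1$ in $u_\sg$, and $\om_{\sg^+}$ has degree $p$ by \eqref{E:GO}. The factor of $\mathcal E$ at $\sg^+$ is $\om_{\sg^+}^k$. So the degree of $\mathcal E$ in $u_\sg$ is at most
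\[-(k+\kappa_\sg)+\kappa_\sg+pk<p^2.\]
Thus each $\SL_2(F_\fl)$-translate of $s_f$ restricts to a polynomial $Q(u)$ obeying these bounds.

\emph{Step 3: automorphisms.} Let $\mathfrak r_\sg$ be the lattice of endomorphisms taking $D_\sg$ into $D'_\sg$ and $D'_\sg$ into $pD_\sg$. Up to homotheties, and after possibly interchanging the ends of the edge, there is a basis in which
\[D_\sg=\langle v_1,v_2\rangle,\quad D'_\sg=\langle pv_1,v_2\rangle,\quad M_\sg=\langle v_1,p^{\delta_\sg}v_2\rangle,\quad M_\sg^\flat=\langle pv_1,p^{\delta_\sg}v_2\rangle.\]
Let $\xi\in\mathfrak r_\sg$. One reads off that $1+p^j\xi$ acts trivially on $M_\sg/p$ if $\delta_\sg<j$. If $\delta_\sg=j$, it acts on $\PP(M_\sg/p)$ as translation by $c_\sg(\xi)$, for a non-zero linear form $c_\sg:\mathfrak r_\sg\to\FF$.

Conjugation by $\sF$ is a semilinear bijection of $\bigoplus\mathfrak r_\sg$, so this lattice is spanned by its $O_p$-module of invariants. Each $c_\sg$ is $\sg$-linear and non-zero on that module. A vector space over a field with $q$ elements is not a union of fewer than $q$ proper subspaces. So there is an invariant $\xi$ with $c_\sg(\xi)\ne0$ for all $\sg\in J$.

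For $b\in O$, divide $1+p^jb\xi$ by the square root in $1+pO_p$ of its determinant. The result lies in $B^1(F\otimes\Q_p)$, and it takes $(M,\cN)$ to the configuration with $u_\sg=c_\sg(\xi)\sg(b)$. So $Q$ vanishes at all these points.

The functions $\prod_\sg\sg(b)^{a_\sg}$ with $0\le a_\sg<p$ are linearly independent on $O/p$. For $\sg\in J'$ we have $\sg(b)^p=\sg^+(b)$ and $\sg^+\notin J$. By the degree bounds, distinct monomials of $Q$ therefore give distinct functions of this kind. Hence $Q=0$, which proves $(*_j)$.
\end{proof}

\begin{cor}\label{C:norm}
Suppose in addition that $p$ is unramified in $K$. If $f$ is a form of level prime to $p$, then $\|f\|$ is the least valuation of a Fourier coefficient of $f$.
\end{cor}
\begin{proof}
Scale $f\ne0$ so that this valuation is zero. By the $q$-expansion principle \cite[Th\'eor\`eme 6.7]{Rap}, $f$ is integral with non-zero reduction. As $R\otimes\Z_p$ is \'etale, $\cH_\sg(A)=\om_\sg\oplus\cN_\sg$ integrally. So the $\Lambda(hf)$ are integral, and they reduce to the values of $s_f$ on an orbit. Now apply Theorem \ref{T:orb}.
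\end{proof}

\section{Determination of the stable valuation}\label{S:end}
\subsection{}
We return to arbitrary $p$. For $e=\pm1$ and a Schwartz function $\Psi$ as in \S\ref{S:ES}, put
\[\|\Psi\|^e=\inf\{\|d(y)\Psi\|:y\in(\Ap)^\times,\ \tau(y)=e\}.\]

\begin{lm}\label{L:m}
$m_r(e)=\|\Phi\|^e$ for $e\in\tau(F_\fl^\times)$.
\end{lm}
\begin{proof}
By Proposition \ref{P:cmp}(1), $m_r(e)$ is the infimum of $\|d(y)\Phi\|$ over the ideles $y=\Nm(t)\det g$, with $t$ trivial at $p$ and $\tau_\fl(\det g)=e$. Let $y$ be any idele prime to $p$ with $\tau(y)=e$. By class field theory and weak approximation, $\alpha y$ has this shape away from $p$ for some totally positive $\alpha\in F$, which may be taken arbitrarily close to $1$ at $p$. Since $E(d(\alpha)\Psi)(z)=E(\Psi)(z/\alpha)$, the lemma follows from Proposition \ref{P:cmp}(2).
\end{proof}

\begin{lm}\label{L:rep}
Let $\Psi$ be a pure tensor with $\Psi_\fl=\Phi_\fl^r$ and $\Psi_v=\Phi_v$, where $v\nmid p\fl$. Let $\Psi'$ be obtained by replacing $\Phi_v$ with $\Phi_v^r$. If $\cW_v$ is invariant under $1+\varpi_v^rO_v$, then
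\[\|\Psi\|^e=\inf_{\alpha\in F_v^\times}\big(w_v(\alpha)+\|\Psi'\|^{e\tau_v(\alpha)}\big).\]
\end{lm}
\begin{proof}
Fix $y$ and put $f=E(d(y)\Psi)$. Let $f_\alpha$ be the form obtained by restricting $\cW_v$ to $\alpha(1+\varpi_v^rO_v)$. By \eqref{E:FC}, it is a $p$-adic unit times $\cW_v(\alpha)E(d(y\alpha^{-1})\Psi')$. So it suffices to show that $\|f\|=\inf_\alpha\|f_\alpha\|$.

Multiplying $\cW_v$ by a $p$-integral test function amounts to applying a $p$-integral combination of the $n(b)$, with $b\in F_v$. Hence $\|f_\alpha\|\ge\|f\|$. Suppose that all these inequalities are strict. For fixed $b$, the function $(\psi_v(b\alpha)-1)\cW_v(\alpha)$ has compact support in $F_v^\times$. It follows that $\|n(b)f-f\|>\|f\|$ for all $b\in F_v$. The $g\in\SL_2(F_v)$ with $\|gf-f\|>\|f\|$ thus form an open subgroup containing all $n(b)$, which must be $\SL_2(F_v)$.

By Proposition \ref{P:cmp}(1) for the prime $v$, we conclude that $v_p(\Lambda(hf)-\Lambda(f))>\|f\|$ for all $h\in\SL_2(F_\fl)$. But some unipotent element of $\SL_2(F_\fl)$ multiplies $f$ by a non-trivial root of unity of $\ell$-power order. So $v_p(\Lambda(hf))>\|f\|$ for all $h$, a contradiction.
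\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{T:B}]
Let $S\ni\fl$ be a large finite set of places prime to $p$, and let $r$ be large. Let $\Phi_S$ be obtained from $\Phi$ by using $\Phi_v^r$ at every $v\in S$. The two lemmas give
\begin{equation}\label{E:S}
m_r(e)=\inf_{(\alpha_v)}\Big(\sum_{v\in S\smallsetminus\{\fl\}}w_v(\alpha_v)+\|\Phi_S\|^{e\prod\tau_v(\alpha_v)}\Big).
\end{equation}
Put $b'=\min(\|\Phi_S\|^+,\|\Phi_S\|^-)$. We claim that
\begin{equation}\label{E:opt}m_r(e)=b'+\sum_{v\in S\smallsetminus\{\fl\}}\min w_v.\end{equation}
The only issue is whether the minima can be attained with the required sign.

In case (N), the Chebotarev theorem gives infinitely many inert $\fq$ for which $1+\theta_\fq$ is a $p$-adic unit. Include one in $S$. By \eqref{E:sph}, $w_\fq$ attains its minimum on elements of either sign, and \eqref{E:opt} follows.

In case (R) with $\fl$ non-split, \eqref{E:opt} holds for the sign with the smaller $m_r(e)$. For the sign with root number $-1$, the $L$-values vanish and $m_r=\infty$. So \eqref{E:opt} holds for the sign with root number $+1$.

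In case (R) with $\fl$ split, we have $W(\chi^*)=1$. Include in $S$ an inert $\fq\nmid2$ at which \eqref{E:sph} holds. By Lemma \ref{L:root}, the previous case applies to $(\chi,\fq)$ with $e=+1$. The right side of \eqref{E:opt} is the same for $\fq$ as for $\fl$. Take a minimizing family $(\alpha_v)$ in \eqref{E:S} for $\fq$, omit $\alpha_\fl$, and put $\alpha_\fq=1$. This proves \eqref{E:opt} for $\fl$.

If $v\nmid p\fl$ is ramified in $K$ and $\chi_v$ is unramified, then $v_p(L(0,\chi_v)^{-1})=\mu_p(\chi_v)$. So \eqref{E:mu}, \eqref{E:opt} and Lemma \ref{L:loc} give $\mu^e=\mu(\chi)+b$, where
\[b=b'+v_p\big((\operatorname{Im}\vt)^\kappa\big)+\sum_{v\mid p,\ v\text{ ramified in }K}v_p(L(0,\chi_v)).\]
For two pairs $(\chi,\fl)$ with the same infinity type, the same $\chi_p$ and the same $\chi_+$, we may use the same $\vt$, $S$ and $r$. Then $\Phi_S$, $E$ and $\Lambda$ are the same, and so is $b$.

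Under the last hypotheses of the theorem, $\vt$ is a $p$-adic unit and $b=b'$. For $v\mid p$, the number $\theta_v$ is $|\varpi_v|^{k-1}$ times a root of unity. By \eqref{E:FC} and \eqref{E:sph}, the Fourier coefficients of every $E(d(y)\Phi_S)$ are therefore integral, and that of $E(\Phi_S)$ at $\alpha=1$ is a unit. Corollary \ref{C:norm} gives $b=0$. The finiteness of $b$ for general $p$ is part of Theorem \ref{T:A}(4), which we prove next.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A}(4)]
If the root number is $-1$, the values vanish and $\mu^e=\infty$. In all other cases (R) holds, or else $\chi$ is not self-dual and (N) holds at every large prime $p'$. We have just shown that $b=0$ at every large $p'$. So infinitely many $L(0,\chi\nu)$ with $\ve(\nu)=e$ are non-zero, and $\mu^e<\infty$ at $p$ by (1).
\end{proof}

\begin{Remark}\label{R:final}
We close with three comments on the scope of the theorems.
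\begin{enumerate}
\item He's conjecture asserts, for ordinary $p$, that the valuation is constant for almost all $\nu$ if $\chi$ is not residually self-dual. If $\chi$ is self-dual, or residually self-dual with $p>2$, it asserts the same among the twists with a given root number, respectively residual root number. By \eqref{E:root}, the residual root number of \cite{He} is also a constant times $\ve(\nu)$. So the conjecture follows from Theorems \ref{T:A} and \ref{T:B}. The critical infinity types with $k\le0$ reduce to ours by the functional equation, whose epsilon factor has $p$-adic valuation independent of $\nu$.

\item Theorem \ref{T:A}(3) fails in degree two. Let $M=\Q(\sqrt{-7})$, $F=\Q(\sqrt5)$ and $K=MF$. Let $\chi_1$ and $\chi_2$ be the self-dual characters of $M$ attached to the twists of $X_0(49)$ by $-3$ and $-15$. Both have root number $-1$, so $\chi=\chi_1\circ\Nm_{K/M}$ is self-dual with root number $+1$. The prime $23$ splits in $M$ and is inert in $F$. With $\fl=23O$ and $p=11$, all of Hsieh's hypotheses hold. But for every finite order character $\nu_0$ of the anticyclotomic $\Z_{23}$-extension of $M$,
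\[L(0,\chi\cdot\nu_0\circ\Nm_{K/M})=L(0,\chi_1\nu_0)L(0,\chi_2\nu_0)=0,\]
since both factors have root number $-1$.

\item For $k=1$, the bound $\kappa_\sg\le p-1$ in (wt) cannot be raised. Let $F=\Q$, let $p>2$ be inert in $K$ and prime to the conductor, and let $\kappa=p$. In the canonical basis of $\cH$ on the Tate curve, $\nabla^pf$ has coefficients
\[\binom pj(k+p-1)\cdots(k+p-j)\,\Big(q\frac d{dq}\Big)^{p-j}f\qquad(0\le j\le p).\]
For integral $f$ they vanish modulo $p$ when $j\ge1$, and the one with $j=0$ is congruent to $q\,df/dq$. Hence $\nabla^pf\equiv h\,\Theta f$, where $h$ is the Hasse invariant and $\Theta$ is the operator of \cite{Kat77}. So $\nabla^pf$ vanishes at supersingular points, and $\|f\|$ exceeds the least valuation of the Fourier coefficients of $f$. By Lemma \ref{L:loc} we get $\mu^e>\mu(\chi)$, and (NV) fails.
\end{enumerate}
\end{Remark}

\end{document}
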